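\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\integers}{\mathbb{Z}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\hthree}{\mathbb{H}^3}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Mod}{\operatorname{Mod}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}

\begin{document}
\title{The space of Kleinian surface groups is cut out by finitely many orbits of inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Finitely many mapping class group orbits of trace conditions decide whether a representation of a closed surface group in $PSL_2\cx$ is discrete and faithful. Consequently the simple closed curves of one finite cover recognize the quasifuchsian representations.
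\end{abstract}

\section{Introduction}

Let $S$ be a closed oriented surface of genus at least two, let $\pi=\pi_1(S)$, and let $AH(S)$ be the space of conjugacy classes of discrete, faithful representations of $\pi$ in $PSL_2\cx$. This paper gives a finite description of $AH(S)$. Bromberg \cite{Br} discovered that the analogous space for the punctured torus is not locally connected, and Magid \cite{Ma} proved the same for $AH(S)$. So no finite list of polynomial inequalities defines $AH(S)$. We show that a finite list is enough once it is moved around by the mapping class group $\Mod(S)$.

Fix a finite generating set for $\pi$. A pair of non-commuting elements has {\em complexity at most $k$} if some automorphism of $\pi$ takes both to words of length at most $k$. There are finitely many orbits of such pairs. Throughout, the identity counts as elliptic.

\begin{theorem}\label{finite}
There is a $k$, depending only on $S$, such that a representation $\rho:\pi\to PSL_2\cx$ is discrete and faithful if and only if no simple closed curve has elliptic image and
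$$|\tr^2\rho(a)-4|+|\tr[\rho(a),\rho(b)]-2|\geq 1$$
for every non-commuting pair $(a,b)$ of complexity at most $k$.
\end{theorem}

The curves being tested have a bounded number of self-intersections. In a finite cover they can be traded for simple curves.

\begin{theorem}\label{virtual}
There is a finite cover $S'$ of $S$ such that the following are equivalent for every representation $\rho:\pi\to PSL_2\cx$.
\begin{enumerate}
\item $\rho$ is quasifuchsian.
\item Every simple closed curve on $S'$ has loxodromic image, and for each $L$ only finitely many have translation length at most $L$.
\item The restriction of $\rho$ to $\pi_1(S')$ lies in an open set of characters on which $\Mod(S')$ acts properly discontinuously.
\end{enumerate}
\end{theorem}

Both results follow from the next one.

\begin{theorem}\label{main}
For every neighborhood $U$ of the identity in $PSL_2\cx$ there is a $k$ with the following property. If $\rho$ is not discrete and faithful, then either a simple closed curve has elliptic image, or the images of some non-commuting pair of complexity at most $k$ are simultaneously conjugate into $U$.
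\end{theorem}

Here is the earlier work closest to these statements.
\begin{itemize}
\item Discreteness criteria: The inequality in Theorem \ref{finite} is J\o rgensen's \cite{Jo}. If it is imposed on all non-commuting pairs the theorem is classical. The new point is the bound on complexity.

\item Punctured tori: Bowditch \cite{Bw} conjectured that the traces of simple closed curves recognize quasifuchsian punctured torus groups. A computer-assisted proof has just appeared \cite{BC}.

\item Closed surfaces: The corresponding conjecture, which goes back to Goldman \cite{Go} (see also Minsky \cite{Mi}), says that every domain of discontinuity for $\Mod(S)$ lies in quasifuchsian space. Souto--Storm \cite{SS} and Lee \cite{Le} showed that such a domain contains no boundary point of quasifuchsian space. This leaves open the possibility of other components. The analogous statement is false in $SL_4\cx$ \cite{TW} and in $PU(2,1)$ \cite{RA}.
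\end{itemize}
Theorem \ref{virtual} proves the conjecture virtually, in every genus. We do not prove that one can take $S'=S$, and our argument gives no numerical value for $k$.

Theorem \ref{finite} also has a place in Sullivan's dictionary. The connectedness locus of polynomials is topologically wild, but it is defined by asking that finitely many inequalities persist under iteration. The same is now true of $AH(S)$, with $\Mod(S)$ in the role of the iterates.

We end the introduction with an outline of the proof. A representation that passes the tests looks nearly Kleinian from each Lipschitz surface it admits. We try to build its quotient manifold by stacking these approximate models. The surfaces along which we glue must be embedded in the models on both sides. Near a short curve this can fail, because of the wrapping found by Anderson and Canary \cite{AC1} that also underlies Bromberg's theorem. We therefore cut along all curves that become parabolic, and use least area surfaces that embed in every possible model (Section 3). Further, the constants must not deteriorate as the stack grows. A second passage to the limit restores them after each step (Section 4). Theorem \ref{virtual} is deduced in Section 5.

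\section{Preliminaries}

\subsection{Kleinian surface groups}

Kleinian groups are torsion free. We write $M_\Gamma=\hthree/\Gamma$, and $\hull(\Gamma)$ for the convex hull of the limit set $\Lambda(\Gamma)$. A {\em surface group} $H$ is a discrete, faithful image of $\pi_1(Y)$ with parabolic boundary curves. Here $Y\subseteq S$ is a connected essential subsurface with $\chi(Y)<0$.

We use the structure theory of Thurston and Bonahon \cite{Th,Bo}. The manifold $M_H$ is homeomorphic to $\operatorname{int}Y\times\reals$, and the orientations distinguish top from bottom. The accidental parabolics form two multicurves with no common component, the {\em upper} and {\em lower} parabolics. An accidental parabolic of a subsurface is on the same side for the subsurface as for $Y$. The top ends correspond to the components of the complement of the upper parabolics, and likewise at the bottom. Each end is geometrically finite or degenerate, and pleated surfaces exit every degenerate end. If there are no accidental parabolics and no degenerate ends then $H$ is quasifuchsian. In that case $\Lambda(H)$ is a Jordan curve of measure zero bounding a {\em top disk} and a {\em bottom disk}.

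\begin{lemma}\label{filling}
For each $\epsilon>0$ there are $L(\epsilon)$ and $\epsilon'>0$, depending otherwise only on $S$, with the following property. Let $H$ be a surface group and let $x\in\hull(H)$ be moved at least $\epsilon$ by every non-trivial element of $H$. Then two non-commuting loxodromics of $H$ move $x$ at most $L(\epsilon)$. In any Kleinian group containing $H$, every non-trivial element moves $x$ at least $\epsilon'$.
\end{lemma}

{\bf Proof.} By the filling theorem \cite{Th,Ca,Fa}, each point of the convex core is uniformly close to a simplicial hyperbolic surface that is a homotopy equivalence. The area of this surface is bounded, which gives the two loxodromics. An element moving $x$ very little would commute with its conjugates by both of them, by the Margulis lemma. This is impossible. \qed

\subsection{Surfaces in 3-manifolds}

We need the following result of Freedman, Hass and Scott \cite[\S\S5--7]{FHS}. In an orientable irreducible Riemannian 3-manifold, consider $\pi_1$-injective, boundary incompressible maps of compact orientable surfaces that have least area in their proper homotopy classes. Such a map, if homotopic to an embedding, is an embedding or double covers a one-sided embedded surface. Two such maps, if homotopic to disjoint maps, have disjoint or equal images.

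We also use the annulus theorem \cite{CF} and two facts of Waldhausen \cite{Wa}. Incompressible surfaces in $Y\times\reals$ with negative Euler characteristic and boundary in $\partial Y\times\reals$ are level surfaces. Homotopic systems of disjoint incompressible surfaces are isotopic, up to the order of parallel components.

An oriented surface in an oriented 3-manifold has an upper and a lower side.

\begin{lemma}\label{sides}
Let $\Sigma$ and $\Sigma'$ be closed connected oriented embedded surfaces in a connected oriented 3-manifold $N$. Assume that $\Sigma$ separates, that $\Sigma-\Sigma'$ bounds a chain supported in $Z$, and that $N-Z$ meets both sides of $\Sigma$. Then $\Sigma'$ separates and the two upper sides agree outside $Z$.
\end{lemma}

{\bf Proof.} Every loop has zero intersection number with $\Sigma'$, so $\Sigma'$ separates. The indicator functions of the upper sides differ by a constant outside $Z$. The first takes both values there, so the constant is zero. \qed

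\subsection{Incomplete manifolds and tubes}

Let $\rho:\pi\to PSL_2\cx$ be any representation. A {\em $\rho$-manifold} is a connected oriented hyperbolic 3-manifold $N$, usually incomplete, with a regular $\pi$-cover $\tilde N$ and a $\rho$-equivariant developing map $\tilde N\to\hthree$. It is {\em $r$-complete} at a set if the closed $r$-balls about points of the set are compact.

The local form of the Margulis lemma \cite[Theorem 1]{KW} says that sufficiently short loops at the center of a compact unit ball generate a virtually nilpotent subgroup of its fundamental group. So there is a $\mu\in(0,1)$ such that, if $N$ is $1$-complete at $x$, the loops at $x$ of length at most $\mu$ commute in $\pi$. We take $\mu$ to be a Margulis constant for Kleinian groups as well.

We fix three more constants. Choose $L_0$ so that every hyperbolic structure on $S$ has a point with two non-commuting loops of length at most $L_0$. Choose $c$ so that a point moved at most $L_0$ by two non-commuting elements of a Kleinian group is at distance less than $c$ from its hull. Then choose $\eta>0$ so small that the following hold for a surface group $H$ in a Kleinian group $\Gamma$.
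\begin{itemize}
\item[(a)] A point of any complete hyperbolic 3-manifold with an essential loop of length at most $\eta$ is at distance more than $4$ from the $\mu$-thick part.
\item[(b)] If $b\in\Gamma$ is parabolic and the horoball $\{x:d(x,bx)\le3\eta\}$ meets $\hull(H)$, then $b$ fixes a parabolic point of $H$.
\item[(c)] A boundary component of the convex core of $M_H$ comes within $c$ of such a horoball only in one of its own cusps, and it is totally geodesic there.
\end{itemize}
Property (b) comes from Lemma \ref{filling}. Property (c) comes from the Margulis lemma and the fact that bending laminations avoid a uniform neighborhood of the cusps.

Call $N$ {\em full} if it is $1$-complete at every point with a geodesic loop of length at most $\eta$. Let $N$ be full and let $b\in\pi$ be a simple closed curve with $\rho(b)$ not elliptic. Consider a component of the set of $x\in\tilde N$ that are joined to $bx$ by a geodesic of length at most $\eta$. Unit balls about its points develop isometrically. So the component covers the convex set $\{y:d(y,\rho(b)y)\le\eta\}$, and is therefore isometric to it. By the Margulis lemma its quotient by $\langle b\rangle$ embeds in $N$. We call the image a {\em tube}, even when $\rho(b)$ is parabolic. Two tubes are equal or disjoint.

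\subsection{Limits}

Fix an open neighborhood $U$ as in Theorem \ref{main}. A representation is {\em $k$-admissible} if neither alternative of that theorem holds. Let $\rho_n$ be a sequence with $\rho_n$ $n$-admissible. Limits, boundedness and the phrase ``almost all $n$'' refer to a fixed non-principal ultrafilter.

Let $\pi^*$ be the ultrapower of $\pi$. An element $(b_n)$ is {\em simple} if the $b_n$ are simple closed curves. Its centralizer is $\langle b\rangle^*=\{(b_n^{j_n})\}$, and commuting simple elements agree up to inverse. Given a sequence $p=(p_n)$ of framed points of $\hthree$, let $G_p\subset\pi^*$ consist of those $(g_n)$ with $d(p_n,\rho_n(g_n)p_n)$ bounded. Passing to the limit gives a homomorphism $G_p\to PSL_2\cx$. A {\em limit group} is a subgroup of some $G_p$ on which this homomorphism is discrete and faithful. We identify it with its image.

\begin{lemma}\label{patch}
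Let $\phi=(\phi_n)$ be automorphisms of $\pi$ and let $Y$ be a connected essential subsurface with $\chi(Y)<0$. If $\phi(\pi_1(Y))$ lies in $G_p$ then it is a limit group.
\end{lemma}

{\bf Proof.} Otherwise there are non-trivial $g_i\in\pi_1(Y)$ whose limit images tend to the identity. Fix non-commuting $x,y\in\pi_1(Y)$. Each $g_i$ fails to commute with $xg_ix^{-1}$ or with $yg_iy^{-1}$. For one large $i$ we get a non-commuting pair whose limit images lie in $U$. Its images under the $\phi_n$ have bounded complexity, contrary to admissibility. \qed

When the $\phi_n$ preserve orientation and the boundary curves are parabolic we call this surface group a {\em patch}. For a limit group $\Gamma$, let $M^0_\Gamma$ be the result of removing from $M_\Gamma$ the cusps $\{x:d(x,bx)<\eta\}$ of all simple parabolics $b\in\Gamma$.

We move between sequences and limits in two standard ways \cite{CEG}. First, a compact submanifold of $M_\Gamma$ has, for almost all $n$, a hyperbolic structure with holonomy given by $\rho_n$, and these structures converge smoothly. We say that we {\em transfer} it. Second, suppose that the $\rho_n$-manifold $N_n$ is $r_n$-complete at $x_n$, that $r_n\to\infty$, and that there are non-commuting loops of bounded length at $x_n$. The Margulis lemma prevents collapse. So $(N_n,x_n)$ converges to $M_\Gamma$, where $\Gamma$ is the limit group of all loops of bounded length.

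\section{The model manifold}

We keep the sequence $\rho_n$ throughout this section. Starting with a collection of patches that make up $S$, we build a complete manifold that accounts for every tube within bounded distance of them.

\subsection{Pieces}

A {\em system} is a multicurve $P\subset S$, possibly empty, together with a sequence $\phi$ such that each component of $S-P$ gives a patch. The base point may depend on the component. These patches are the {\em pieces}, and the curves of $P$ are the {\em nodes}. The system is {\em reduced} if no piece has an accidental parabolic. Any system can be made reduced by adding nodes.

A limit group $\Gamma$ {\em carries} a reduced system if, for some of the pieces, one $\pi^*$-conjugate of each is given as a subgroup of $\Gamma$. The $\Gamma$-conjugates of these subgroups are the {\em piece groups}. The next lemma adapts a familiar comparison of algebraic and geometric limits \cite{ACCS}.

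\begin{lemma}\label{intersect}
Distinct piece groups have no loxodromic in common, and each is its own normalizer in $\Gamma$. They share at most one parabolic point. If both are quasifuchsian their limit sets have no other common point.
\end{lemma}

{\bf Proof.} Apply $\phi^{-1}$. A common loxodromic $a$ is non-peripheral, so both groups come from the same component $Y$. Write them as $H$ and $gHg^{-1}$ with $g\in\Gamma$. Non-peripheral elements of $\pi_1(Y)$ that are conjugate in $\pi$ are conjugate in $\pi_1(Y)$. So after multiplying $g$ by an element of $H$ we can assume it commutes with $a$. Since $\Gamma$ is discrete, a non-zero power of $g$ lies in $\langle a\rangle$. As $\pi_1(Y)$ is closed under taking roots in $\pi$, we get $g\in H$. This proves the first sentence.

At a common parabolic point the two simple generators commute, so they generate the same group. Two such points would produce a common loxodromic. Finally, Susskind and Swarup \cite{SuSw} showed that a common limit point of two geometrically finite subgroups of a Kleinian group is a limit point of their intersection or a parabolic point of both. \qed

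\begin{lemma}\label{deep}
Each degenerate end of a piece $H$ has a neighborhood in $M_H^0$, independent of $\Gamma$, whose preimage in $\hthree$ misses the hull of every other piece group.
\end{lemma}

{\bf Proof.} Let $x\in\hull(H)\cap\hull(H')$ lie over $M_H^0$, where $H'\ne H$. An element of $H$ moving $x$ very little is loxodromic. By Lemma \ref{filling} for $H'$ it commutes with a non-trivial element of $H'$, contrary to Lemma \ref{intersect}. So Lemma \ref{filling} for $H$ gives a uniform $\epsilon$ such that $\Gamma$ moves $x$ at least $\epsilon$. Put $L=L(\epsilon)$. There is a uniform bound $q$ on the number of elements of $\Gamma$ moving $x$ at most $L$.

Suppose that the ball of radius $qL$ about $x$ lies in $\hull(H)$. Choose a loxodromic $a\in H'$ moving $x$ at most $L$. Then $x$ is in the hulls of the groups $a^{-j}Ha^j$ for $0\le j\le q$. Each contains a loxodromic moving $x$ at most $L$, so two of them share one. Hence a non-zero power of $a$ lies in $H$, a contradiction. Points of $M_H^0$ far out in a degenerate end are more than $qL$ from the boundary of the convex core, and the lemma follows. \qed

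\subsection{Walls}

\begin{prop}\label{walls}
Each piece $H$ of a reduced system has a level surface in $M_H^0$, contained in the convex core, with the following property. In every $\Gamma$ carrying the system these surfaces project to disjoint properly embedded surfaces in $M_\Gamma^0$.

If $H$ is not quasifuchsian, any level surface far enough out a degenerate end will do. If quasifuchsian pieces of two different systems are properly homotopic to disjoint surfaces in $M^0_\Gamma$, then their chosen surfaces are disjoint or equal.
\end{prop}

We call these surfaces {\em walls}.

\medskip
{\bf Proof.} Lemma \ref{deep} settles every assertion involving a piece that is not quasifuchsian. We now consider the others.

In each simple cusp change the metric on the collar where $b$ has displacement between $\eta$ and $3\eta$. Replace the warping function $e^{-t}$ by one fixed convex function that is constant near the boundary. The new metric has non-positive curvature and totally geodesic boundary. By (b) the convex core of $M_H$ meets only its own collars, and by (c) it meets them in slabs with totally geodesic sides. Its part in $M_H^0$ is therefore compact and locally convex, with a metric that does not depend on $\Gamma$.

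Nearest point retraction to this set does not increase area. So it contains a least area surface in the proper homotopy class of a level, and this surface is embedded \cite{FHS}. We choose one as the wall. The same retraction, in the cover of $M_\Gamma^0$ associated to $H$, shows that the wall projects to a least area surface in $M_\Gamma^0$. It cannot double cover its image, because $H$ is its own normalizer. Walls of different pieces cannot have the same image. By \cite{FHS} it remains to show that the quasifuchsian pieces are homotopic to disjoint embeddings.

For this we use the visual core of Anderson and Canary \cite{AC2}. Let $u_H(x)$ be the visual measure of the top disk as seen from $x$, normalized to total mass one. The set $\{u_H=1/2\}$ lies in $\hull(H)$. For distinct piece groups the limit curves meet in at most one point, so a disk of one is properly contained in a disk of the other. Hence the sets $\{u_H=1/2\}$ are pairwise disjoint. Their images in the $M_H^0$ are compact, so nearby regular level sets project to disjoint embedded surfaces in $M^0_\Gamma$. Each separates the two ends of $M_H^0$.

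Compress the union of these surfaces until it is incompressible. The part coming from $H$ still lifts to $M_H^0$, where it is homologous to a level. One of its components is therefore a level surface. \qed

\subsection{Joining pieces}

Let $b$ be a node of a reduced system. Let $X\subset G_p$ and $Y$ be the two subgroups adjacent to $\langle b\rangle$ in the splitting of $\pi$ along the nodes. They may come from the same piece. Normalize the limit so that $b(z)=z+1$, and put $Z(b)=\langle b\rangle^*\cap G_p$. This group acts by translations.

A {\em twist} of $Y$ is a conjugate by an element of $\langle b\rangle^*$. If a twist lies in $G_p$ then, after composing the $\phi_n$ with Dehn twists, the subsurface obtained by erasing the node is a patch. We say that the node has been {\em joined}.

\begin{lemma}\label{lattice}
Either $Z(b)=\langle b\rangle$, or $Z(b)$ maps isomorphically to a lattice in $\cx$. In the second case the node can be joined and $X$ and $Y$ are quasifuchsian.
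\end{lemma}

{\bf Proof.} If almost all $\rho_n(b_n)$ are parabolic then $Z(b)=\langle b\rangle$. Otherwise they are loxodromic, with complex lengths $\lambda_n\to0$. The complex one-parameter group through $\rho_n(b_n)$ is $\cx/w_n\integers$, where $w_n=2\pi i/\lambda_n$ and $b_n$ corresponds to $1$. Its orbit through $p_n$ is a flat cylinder converging to a horosphere. So the image of $Z(b)$ is the limit of the groups $\integers+w_n\integers$. Since simple curves are not elliptic, $\Im w_n\neq0$.

If $|\Im w_n|\to\infty$ then $Z(b)=\langle b\rangle$. Assume instead that $\Im w_n$ is bounded. The base point of $Y$ is a bounded distance from the cylinder, because $b$ has a parabolic limit there too. The tori $\cx/(\integers+w_n\integers)$ have bounded diameter, so a twist of $Y$ lies in $G_p$. The same is then true of all its $Z(b)$-conjugates. Lemmas \ref{intersect} and \ref{deep} apply in each of the resulting patches.

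The imaginary parts of $Z(b)$ are unbounded. A neighborhood of a degenerate end of $X$ would meet the horosphere in a half-plane, and some translate of $\hull(Y)$ would meet this half-plane. By Lemma \ref{deep}, $X$ is quasifuchsian. By symmetry so is $Y$.

If $\Im w_n\to0$ then the imaginary parts of $Z(b)$ fill $\reals$. Some translate of the periodic curve $\Lambda(Y)$ then has the same maximal height as $\Lambda(X)$. The two curves meet in $\cx$ as well as at $\infty$, contrary to Lemma \ref{intersect}. So $|\Im w_n|$ has a finite positive limit, which gives the lattice. \qed

A join is an {\em upper join} if $b$ is a lower parabolic of the joined patch, so that the tops of $X$ and $Y$ face each other. Otherwise it is a {\em lower join}. If $Z(b)=\langle b\rangle$ there is at most one join, and we call it {\em nearest}. In the lattice case the translates of $\Lambda(Y)$ are disjoint from $\Lambda(X)$ in $\cx$. The {\em nearest} upper join uses the first translate in the top disk of $X$, and the nearest lower join uses the first in the bottom disk. For punctured tori these are the two consecutive translates in Bromberg's discreteness criterion \cite[\S4]{Br}.

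Making all the nearest upper joins produces the {\em upper patches} $W$ of the system. The joined nodes are lower parabolics of $W$. There are no other lower parabolics, since the system is reduced. So the bottom ends of $W$ are the pieces, and the walls cut these ends off $M_W^0$. Call what remains the {\em upper part} of $W$. Lower patches and their lower parts are defined in the same way.

Given a reduced system $\cY$, glue all the upper and lower parts along the walls and restore the cusps. The result $M(\cY)$ is a complete hyperbolic manifold, possibly disconnected. The fundamental group of a component maps to some $G_p$, and the limit homomorphism gives its holonomy. By completeness it is a limit group. At a lattice node the two nearest joins make up exactly one period, so the cusp group is all of $Z(b)$. It follows that every patch formed by joining nodes of $\cY$, with any twists, lies in the group of a component of $M(\cY)$.

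\subsection{Blocks}

An upper patch may have upper parabolics. Each of them crosses a node. Define the {\em next system} $\cY'$ by adding all these curves as nodes and deleting the nodes they cross. It is reduced.

Cut the upper patches along the nodes that persist. Each resulting patch is either an unchanged piece or a {\em block} $B$. The bottom ends of a block are pieces of $\cY$ and its top ends are pieces of $\cY'$. The following lemma says that this process creates no wrapping.

\begin{lemma}\label{nowrap}
At a new node, the join of pieces of $\cY'$ that occurs in the block is the nearest lower join. At a persisting node interior to an upper patch $W$, the join of pieces of $\cY'$ that occurs in $W$ is the nearest upper join.
\end{lemma}

{\bf Proof.} Only lattice nodes need an argument. Let $b$ be a new node in the block $B$, with adjacent groups $X,Y\subset B$. We regard $B$ as a subgroup of the group $\Gamma$ of a component of $M(\cY')$. Suppose that the join is not nearest. Then some $Z(b)$-conjugate $Y_1$ of $Y$ has its limit curve strictly between those of $X$ and $Y$. Lift the wall of $Y_1$ to $\hthree$ and extend it vertically into its horoballs. This gives a plane $\Pi$ separating the lifted walls of $X$ and $Y$.

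Some old node $\gamma\in B$ crosses $b$. Choose it so that its axis, in the tree for the splitting of $B$ along the new nodes, contains the edge from $X$ to $Y$. Follow the axis by a $\gamma$-invariant path in $\hthree$ that runs in the lifted walls and in the horoballs of the edges.

In the splitting of $\pi^*$ the groups $Y$ and $Y_1$ fix the same vertex. So $Y_1$ is not a vertex group of $B$, and $\Pi$ misses all these walls. For the same reason, if $\Pi$ enters the horoball of an edge of the axis, then that horoball belongs to both $Y$ and $Y_1$. By Lemma \ref{intersect} it is the horoball of $b$. The two ends of the path are therefore on opposite sides of $\Pi$.

Since $\gamma$ is parabolic, both ends converge to its fixed point. This point must lie in $\Lambda(Y_1)$. It is not conical, so it is a parabolic point of $Y_1$. Then $\gamma$ is conjugate to a node of $\cY'$, which is absurd because it crosses $b$.

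Now let $b$ persist. Let $X,Y$ be the old adjacent groups and $X',Y'$ the new ones. Write $h$ for the maximal height of a limit curve and $t>0$ for the vertical period of $Z(b)$. We can assume $0<h(Y)-h(X)<t$. The limit set of $W$ lies between $\Lambda(X)$ and $\Lambda(Y)$, and $b$ is still a lower parabolic. So $0<h(Y')-h(X')<t$ as well. \qed

We now repeat the construction indefinitely. The result resembles the geometric limits of surface groups described in \cite{KT,BCM,OS}, although the $\rho_n$ are not known to be discrete.

\begin{prop}\label{model}
For each reduced system $\cY$ there is a complete hyperbolic manifold $M$, with finitely many components, each given by a limit group, such that the following hold.
\begin{enumerate}
\item The walls of $\cY$ divide $M^0$ into an upper and a lower half, both non-compact. Every patch formed by joining nodes of $\cY$ lies in the group of a component.
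\item Every cusp belongs to a simple element $b$ and has group $Z(b)$. A node of $\cY$ gives two cusps if it cannot be joined and one otherwise.
\item The upper half has a finite set of geometrically finite ends with the following property. For each compact $K\subset M^0$ there is a system whose pieces are disjoint embedded surfaces in the upper half. Together with the walls of $\cY$ they bound a compact region containing the upper half of $K$. Each of them either cuts off a product neighborhood of one of the given ends, or is homotopic to a pleated surface by a homotopy that misses $K$. The two boundary curves for a node lie on one cusp, or on the two cusps of a node of $\cY$. The same holds for the lower half.
\end{enumerate}
\end{prop}

{\bf Proof.} Put $\cY_0=\cY$ and $\cY_{j+1}=\cY_j'$ for $j\geq0$. Define $\cY_{-j}$ in the same way with top and bottom exchanged. Choose a wall for each piece that occurs. By Proposition \ref{walls}, taking degenerate walls far enough out, the top and bottom walls of each block $B$ are disjoint. They bound a compact core of $M_B^0$.

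Glue along walls the cores of the blocks between levels $-j$ and $j$, the upper parts for $\cY_j$, and the lower parts for $\cY_{-j}$. Restoring the cusps gives a complete manifold $M_j$, whose components are again given by limit groups. By the second statement of Lemma \ref{nowrap}, the upper patches of $\cY_j$ are formed from blocks, pieces and joins that all occur in $M_{j+1}$. So the groups increase with $j$. By the first statement, the cusp group of a new node $b$ is all of $Z(b)$.

An increasing union of non-elementary Kleinian groups is Kleinian. Let $M$ be given by the unions. Any parabolic of $M_j$ belongs to the cusp of a node in $M_{j+1}$, so (2) holds. The block cores embed compatibly in all later $M_j$, so they embed in $M$.

We claim that a compact set $K\subset M^0$ meets the images of the convex cores of only finitely many pieces. If it meets one, the filling theorem gives a simplicial hyperbolic surface for that piece passing near $K$. Away from its cusps and from the Margulis tubes of closed geodesics, this surface consists of boundedly many sets of bounded diameter. Here we use that the piece has no accidental parabolics. Those Margulis tubes are compact and locally finite. So the surface reaches each of its cusps inside a compact set depending only on $K$. Only finitely many cusps meet that set. A piece first appearing at a level $j\ne0$ is adjacent to a node first appearing at that level, and different nodes have different cusps. The claim follows.

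Call a piece {\em permanent} if it belongs to $\cY_j$ for all large $j$. Suppose that a permanent piece has an upper join at some node. The limit sets of its successive neighbors there stay in a fixed horizontal strip. By the claim, the neighbor is eventually permanent too. So for large $j$ the permanent pieces make up entire upper patches. Such a patch has no upper parabolics. It therefore has a single top end, and its upper part embeds in $M$.

The block cores, these upper parts, and the corresponding lower parts form a locally finite union that is open and closed in $M^0$. This gives (1). For (3), take the geometrically finite top ends of the permanent upper patches as the given ends. Choose $j$ large. Use a level surface far out the top end of each permanent upper patch, and use the walls of the other pieces of $\cY_j$. A level surface far out a degenerate end is homotopic to a pleated surface within the end. Each of the walls is homotopic to a pleated surface within the convex core of its piece, which misses $K$ by the claim. \qed

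\subsection{From the limit to the sequence}

Suppose that the boundary curves of some surfaces lie in pairs on tubes. To {\em close up} the surfaces is to join each pair by an annulus properly embedded in its tube.

\begin{lemma}\label{transfer}
For almost all $n$ there are full $\rho_n$-manifolds $F_n$ that converge, at suitable base points, to the components of $M$. They are $4$-complete along their tubes. The transferred walls of $\cY$ close up to a separating copy of $S$ whose fundamental group maps isomorphically to $\pi$. So do the surfaces in (3) of Proposition \ref{model}.
\end{lemma}

{\bf Proof.} This is the gluing used in hyperbolic Dehn filling \cite{Th}. Take a large compact submanifold of the complement of the $\mu$-thin cusps of $M$. Choose it to contain every compact component of the $\mu$-thin part that it meets. Choose it also to meet each cusp boundary in a whole torus, a straight annulus, or not at all. Transfer it.

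For each cusp that it meets, attach the $\mu$-thin part of $\hthree/\langle\rho_n(b_n)\rangle$. The cyclic groups converge geometrically to $Z(b)$, which is the cusp group. So after a small adjustment the torus or annulus embeds in the boundary of this thin part. For a node of $\cY$ that cannot be joined, use one thin part for both cusps. The distance between the two annuli tends to infinity, since no twist is bounded, so they are disjoint.

Let $F_n$ be the interior of the result, and let the compact submanifold exhaust slowly as $n$ grows. The frontier is in the thick part, so (a) gives fullness and completeness along the tubes. The division into upper and lower halves extends across each tube once the annulus is added. Closing up reassembles the splitting of $\pi$ along the nodes, up to Dehn twists. \qed

\section{Discreteness}

\subsection{Stations}

Fix a metric on $S$ and one multicurve of each topological type, with annular neighborhoods. An {\em $m$-station} in a full $\rho$-manifold $N$ is an embedding $f:S\to N$, inducing an orientation preserving isomorphism to $\pi$, together with one of these multicurves, such that the following hold.
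\begin{enumerate}
\item Each annulus is properly embedded in a tube for its core curve. The complementary {\em pieces} miss the interiors of these tubes, and $f$ is $m$-Lipschitz on the pieces.
\item Let $N'$ be any full $\rho$-manifold and let $f':S\to N'$ have the same equivariant developing map as $f$. If $N'$ is $m$-complete at the images of the pieces, then $f'$ is an embedding satisfying (1).
\end{enumerate}
Condition (2) will allow us to discard what lies on one side of a station and replace it with a model.

Let $p\in\hthree$, and let $E\subset\pi$ be a finite set containing two non-commuting elements that move $p$ at most $L_0$. A {\em rose} for $(p,E)$ in $N$ is a wedge of geodesic loops representing the elements of $E$, with vertex developing to $p$. We always require $N$ to be $1$-complete along a rose.

An {\em $m$-realization} of $(p,E)$ consists of a full $\rho$-manifold $N$, a rose $\alpha$, and disjoint $m$-stations $T^-$ and $T^+$, with three properties:
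\begin{itemize}
\item The stations bound a compact region $C$ lying above $T^-$ and below $T^+$.
\item The pieces of each station miss the interiors of the tubes of both.
\item The rose can be homotoped, with tracks of length at most $m$, into the union $\hat C$ of $C$ and these tubes.
\end{itemize}
An $m$-realization is an $m'$-realization for every $m'\geq m$.

\begin{prop}\label{step}
There are $m$ and $k$ such that the following hold for every $k$-admissible $\rho$.
\begin{itemize}
\item[(A)] Some $(p,E)$ has an $m$-realization.
\item[(B)] If $(p,E)$ has an $m$-realization and $g,h\in E\cup E^{-1}$, then so does $(p,E\cup\{gh\})$.
\end{itemize}
\end{prop}

The proof takes two limits. In the first, $m$ is fixed and $k\to\infty$. In the second, $m\to\infty$.

\subsection{Enlarging a realization}

In a geometrically finite end of a complete manifold, consider the surface at distance $c$ from the convex core. Its part outside the simple cusps is a {\em convex piece}. By (c) it meets only its own cusps, and does so in straight circles. The corresponding boundary component of the convex core is its {\em pleated surface}.

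\begin{lemma}\label{enlarge}
Fix $m$ and $r$, and let $\rho_n$ be $n$-admissible. Suppose that $(p_n,E_n)$ has an $m$-realization and that $g_n,h_n\in E_n\cup E_n^{-1}$. Then for almost all $n$ there is a full $\rho_n$-manifold $N_n'$ with a rose $\alpha_n$ for $(p_n,E_n\cup\{g_nh_n\})$. It contains two homologous, separating, embedded copies $O_n^\pm$ of $S$, each inducing an isomorphism to $\pi$, such that the following hold.
\begin{enumerate}
\item The $N'_n$ converge at finitely many base points to a complete manifold $M'$. Each $O_n^\pm$ is obtained by transferring and closing up a fixed system of surfaces in $M'$.
\item Outside the tubes of $O_n^\pm$, the closed region above $O_n^+$, the closed region below $O_n^-$, and $\alpha_n$ are pairwise disjoint.
\item Each piece of $O_n^+$ is convex or {\em remote}. A remote piece comes with a homotopy to a pleated surface in $M'$. Outside the tubes of $O_n^\pm$, this homotopy is more than $r$ from $\alpha_n$, from all convex pieces, from the region below $O_n^-$, and from the homotopies for $O_n^-$. The symmetric statement holds for $O_n^-$.
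\end{enumerate}
If no realizations are given, the same conclusions hold with $\alpha_n$ a rose for some $(p_n,E_n)$.
\end{lemma}

{\bf Proof.} We suppress $n$ when no confusion can result.

{\em Replacing the two sides.} The pieces of $T^+$ are $m$-Lipschitz, so their groups are bounded and Lemma \ref{patch} applies. If a node has a loxodromic limit then its tube has bounded diameter, and after twisting we can erase that node. This leaves a system. Add nodes to make it reduced, and let $M^+$ and $F_n^+$ be given by Proposition \ref{model} and Lemma \ref{transfer}.

By (1) of Proposition \ref{model} the limiting developing maps of the pieces of $T^+$ descend to $M^+$. So for almost all $n$ the pieces map to $F_n^+$ with their original developing maps, and these maps extend over the annuli in the tubes. Because $T^+$ is a station, the resulting map of $S$ is an embedding. It is homologous to the closed up walls by a chain supported in the tubes and a fixed compact set. By Lemma \ref{sides} it separates $F_n^+$, and outside that support its sides are those of the walls. Do the same for $T^-$.

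Form $N_n'$ from the part of $F_n^-$ below $T^-$, the region $C$, and the part of $F_n^+$ above $T^+$. The tubes of $T^\pm$ are reassembled, so $\hat C$ embeds in $N_n'$. The new manifold is $4$-complete along $C$, and the $F_n^\pm$ are full. Hence $N'_n$ is full. Its radius of completeness at the pieces of $T^\pm$ tends to infinity. Let $M'$ be the union of the limits based at these pieces.

{\em The rose.} Let $\alpha$ be the given rose and let $\alpha^0\subset\hat C$ be the result of its homotopy. We claim there is a $D$ such that each point of $\alpha^0$ either is within $D$ of a piece of $T^\pm$, or has its $(m+2)$-ball in $\hat C$.

The frontier of $\hat C$ consists of the pieces and of annuli in the boundaries of tubes. If the claim fails, there are points $x_n\in\alpha^0$ within $m+2$ of such an annulus whose distance from the pieces tends to infinity. Then larger and larger balls of $\hat C$ about $x_n$ lie in one tube, and the developed tube converges to a horoball. The developed curves $\alpha^0$ and $\alpha$ stay within $m$ of each other. So $\alpha^0$ remains in the tube while $\alpha$ travels any bounded distance from the point corresponding to $x_n$. The vertex is not within bounded distance, since its two short non-commuting loops cannot be homotoped into a tube. In the limit we get a complete geodesic that stays within $m$ of a horoball. This is impossible, and the claim is proved.

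It follows that $N_n'$ is $(m+2)$-complete along $\alpha^0$. We can therefore reverse the homotopy in $N_n'$ and recover the rose there, with $N_n'$ $2$-complete along it. A geodesic triangle lies within distance less than $1$ of any two of its sides. So the loops for $g$ and $h$ can be straightened to a geodesic loop for $gh$. The enlarged rose $\alpha_n$ lies in the union of $\hat C$ and the $(D+m+1)$-neighborhood of the pieces of $T^\pm$.

{\em The outer surfaces.} Apply (3) of Proposition \ref{model} to the upper half of $M^+$. Take $K$ large enough to account for the neighborhood just mentioned and for the fixed compact set used with Lemma \ref{sides}. Include also the tubes of $T^+$ that have bounded diameter. If the cusp of a node of $T^+$ meets the upper half in a compact set, include that set in $K$. The remaining tubes of $T^+$ will be tubes of the new surface.

Transfer the resulting surfaces to $N_n'$ and close them up there to get $O_n^+$. Define $O_n^-$ from the lower half of $M^-$. These surfaces separate, are homologous to $T^\pm$, and satisfy (2).

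Each of the given geometrically finite ends is also an end of $M'$. Move the piece that cuts it off, by an isotopy, to the convex piece of that end. Distinct ends have disjoint regions beyond their convex pieces. We check that $\alpha_n$ misses the compact region swept out.

Let $\Omega$ be a component of the domain of discontinuity lying over the end. A limit of points of $\alpha_n$ lies on a geodesic in $\hthree$, each of whose ends is either infinite or a lift of the vertex. The vertex is at distance less than $c$ from the hull, by the choice of $c$. An infinite end cannot converge to a point of $\Omega$, for then it would eventually lie beyond $O^\pm$ and outside the cusps. So the geodesic is at distance less than $c$ from the convex hull of the complement of $\Omega$. It misses the region beyond the convex piece, and (2) is preserved.

The convex pieces do not depend on $K$. As $K$ grows, the homotopies of the other pieces of $O^+$ leave every compact subset of $(M^+)^0$. Their distance from $T^+$, extended vertically into its cusps, therefore tends to infinity. The same is true below. So (3) holds when $K$ is large.

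{\em The case with no given realization.} By Deroin and Tholozan \cite{DT}, each $\rho_n$ admits an equivariant $1$-Lipschitz map from the universal cover of a hyperbolic structure on $S$. The curves whose lengths tend to zero are the nodes of a system. Let $p_n$ be the image of a point with two non-commuting loops of length at most $L_0$, and let $E_n$ consist of these loops. Make the system reduced and put $N_n'=F_n$. The rose lies in a fixed compact part of the model. Choose the outer surfaces as above from its two halves. \qed

\subsection{Restoring the constants}

{\bf Proof of Proposition \ref{step}.} Suppose that no $m$ and $k$ work. For each $m$ there is then a sequence of $n$-admissible representations for which (A) fails, or a sequence for which (B) fails. Apply Lemma \ref{enlarge} with $r=m$, and select one index $n\geq m$. Take it so large that $N_n'$ is $(1+1/m)$-bi-Lipschitz to $M'$ on the $m$-neighborhoods of the pieces, their pleated surfaces and their homotopies, all truncated at the cusps. We can also assume that $N_n'$ extends beyond these neighborhoods, outside the tubes, on both outer sides.

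Rename the selected objects $\rho_m$, $N_m$, $O_m^\pm$ and $\alpha_m$. As $\rho_m$ is $m$-admissible, Section 3 applies to this new sequence. We will find an $m_0$ such that $\alpha_m$ is part of an $m_0$-realization for almost all $m$. For $m\geq m_0$ this is a contradiction.

Take the limit of the hyperbolic structures on the pleated surfaces for $O_m^+$, adding as nodes the curves that are pinched. Their collars map into tubes. We get a system, which we make reduced by adding more nodes. Do the same for $O_m^-$. The $N_m$ converge at the pieces to finitely many complete manifolds $M_\Gamma$. By (3) of Lemma \ref{enlarge}, each contains only limits of convex pieces, or only limits of remote pieces from one of the two surfaces. We move each piece to its wall.

{\em Convex pieces.} Here the surfaces converge to disjoint embedded surfaces, lying at distance $c$ from a convex subset of $M_\Gamma$. For each of them all accidental parabolics are on the convex side. So they are disjoint, and they are exactly the added nodes. Each is homotopic to its cusp within the convex side. The annulus theorem and cutting and pasting give disjoint embedded annuli realizing these homotopies. Push the surfaces across the annuli into the cusps. Their parts in $M_\Gamma^0$ are now disjoint embedded representatives of the pieces of the two reduced systems.

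By Proposition \ref{walls}, the quasifuchsian walls of the two systems are disjoint or equal. By Lemma \ref{deep}, neighborhoods of the degenerate ends embed in $M_\Gamma^0$. So we can choose the other walls one at a time, each missing those already chosen. Two pieces can be parallel only if one comes from each system. If they are degenerate, choose their walls in the same order as the pieces. If they are quasifuchsian, use one wall for both, and in $N_m$ take two parallel copies, in that order, whose distance tends to zero.

By Waldhausen's theorem a compactly supported isotopy takes the pieces to their walls. Transfer both isotopies to $N_m$ and apply them to $O_m^\pm$ and $\alpha_m$. The tracks have bounded length, and (2) of Lemma \ref{enlarge} is preserved.

{\em Remote pieces.} Follow the given homotopies to the pleated surfaces. The limits of the pleated surfaces are homotopic to the walls joined by annuli in the cusps. This second homotopy transfers to one supported in the tubes and in a set of bounded diameter about each base point. By (3) of Lemma \ref{enlarge}, outside the tubes both homotopies miss the rose, the other surface with its outer side, and the isotopies of the previous paragraph.

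{\em Closing up.} Adjust the transferred walls slightly so that their boundaries lie exactly on the tubes, and close them up to surfaces $T_m^\pm$. By Lemma \ref{sides} each separates. Outside their tubes, the region above $T_m^+$, the region below $T_m^-$, and the isotoped rose are pairwise disjoint.

If a tube is used by both surfaces, the part of its boundary above $T_m^+$ is disjoint from the part below $T_m^-$. The two pairs of curves are therefore unlinked, and we choose the two annuli to be disjoint. Now $T_m^-$ and $T_m^+$ are disjoint and homologous, with $T_m^-$ below $T_m^+$. They bound a compact region $C$, and the isotoped rose lies in $\hat C$. The pieces converge smoothly to the walls, so they have uniformly Lipschitz parameterizations.

{\em The surfaces are stations.} It remains to check condition (2) in the definition of a station, with a constant independent of $m$. If there were no such constant, we could find $r_m\to\infty$ and maps $f_m':S\to N_m''$ violating the condition, with $N_m''$ full and $r_m$-complete at the pieces.

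Take the limits of $N_m''$ at the pieces. They are given by limit groups carrying the same reduced system, and the pieces converge smoothly to the projections of the walls. By Proposition \ref{walls} these are disjoint and properly embedded. By (b) they stay a definite distance from the other simple cusps. So for almost all $m$ the pieces are embedded, disjoint, and outside the interiors of the tubes.

Each annulus starts on a tube of $N_m''$ and develops into the developed image of that tube. So it is embedded there just as it is in $N_m$. Different nodes have disjoint tubes. Thus $f_m'$ does not violate the condition after all. This gives $m_0$ and finishes the proof. \qed

{\bf Proof of Theorem \ref{main}.} Let $k$ be as in Proposition \ref{step} and let $\rho$ be $k$-admissible. In the proof of (A) we can enlarge the initial set, as follows, so that it generates $\pi$.

Start with the $m$-realization given by (A). A station in it carries all of $\pi$, so every element of $\pi$ is represented by a loop in $\hat C$ at the vertex of the homotoped rose. Allow a rose to have one extra geodesic segment issuing from its vertex, whose far end develops to a point moved at most $L_0$ by two non-commuting geodesic loops, or lying in a tube. Rather than use such segments, it is simpler to choose the initial rose on the original surface. We do this in the next lemma, which we prove below.

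\begin{lemma}\label{generators}
The constants in Proposition \ref{step} can be chosen so that, in addition, the set $E$ in (A) generates $\pi$.
\end{lemma}

Granting the lemma, repeated use of (B) shows that every finite subset of $\pi$ is contained in a set $E$ for which $(p,E)$ has a rose. The point $p$ is always the same. The manifold is $1$-complete at the vertex, so any two elements of $\pi$ that move $p$ at most $\mu$ commute. As in the proof of Lemma \ref{patch}, this implies that $\rho$ is discrete and faithful. \qed

{\bf Proof of Lemma \ref{generators}.} We first record that the proof of (B) applies to graphs other than roses. Take a finite connected graph with a homomorphism from its fundamental group to $\pi$ and an equivariant map of its $\pi$-cover to $\hthree$ that is geodesic on edges. Call it {\em anchored} if at each vertex there are two non-commuting loop edges of length at most $L_0$. Define an $m$-realization of an anchored graph exactly as for a rose.

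The vertex of the rose entered the proof of Lemma \ref{enlarge} in only two ways: it is not in the middle of a long excursion into a tube, and it is at distance less than $c$ from the hull. Both hold for every vertex of an anchored graph. So the proof of Proposition \ref{step} gives the following form of (B). If an anchored graph has an $m$-realization, then so does the graph obtained by adding the geodesic edge homotopic to a path of two edges.

Next we choose a better initial graph. Take the hyperbolic structure and the $1$-Lipschitz map from \cite{DT}, and a Bers pants decomposition. In each pair of pants choose a vertex with three loops of uniformly bounded length representing the boundary curves. We can take $L_0$ to be this bound. Across each curve of the decomposition add an edge that runs from one vertex to the collar, straight across the collar, and on to the other vertex. Choose the parts outside the collar to have uniformly bounded length. Straighten all edges in $\hthree$. The result is an anchored graph whose fundamental group maps onto $\pi$.

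We check that the last case of Lemma \ref{enlarge} holds with this graph in place of the rose. The vertices, and the edges that do not cross a pinched curve, lie in a fixed compact part of the model. An edge crossing a pinched curve $b$ has both endpoints a bounded distance from the tube of $b$, and both pairs of pants meet that tube in $F_n$. By convexity, the developed edge lies in the developed tube except for a segment of bounded length at each end. So the graph maps to $F_n$, which is $1$-complete along it. It lies in the union of a fixed compact set and the tubes of the nodes. This is all that was used in choosing the outer surfaces. The proof of Proposition \ref{step} now gives an $m$-realization of this graph.

Finally, fix a vertex and let $p$ be its developed image. Represent a generating set of $\pi$ by edge loops there. Adding edges one at a time, we obtain a realized graph that contains their geodesic representatives. These loops and the short loops at the vertex form the required rose. \qed

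{\bf Proof of Theorem \ref{finite}.} If $\rho$ is discrete and faithful, then non-commuting elements generate a non-elementary group and the inequality is J\o rgensen's. For the converse, choose $U$ so that the left side of the inequality is less than $1$ on $U\times U$, and apply Theorem \ref{main}. \qed

\section{Simple curves in a finite cover}

Call a representation $\sigma$ of $\pi_1(S')$ {\em recurrent} if $\sigma\circ\psi_j\to\sigma$ for automorphisms $\psi_j$ representing distinct mapping classes. We show that a representation outside $AH(S)$ becomes recurrent on a fixed cover. The tool is Ghys's version of the Zassenhaus lemma, which Rebelo and Roeder \cite{RR} have used in a similar way on cubic surfaces.

\begin{lemma}\label{ghys}
Let $Y$ have genus two and one boundary component. There are distinct mapping classes $\phi_j$ of $Y$ and a neighborhood $V$ of the trivial representation of $\pi_1(Y)$ on which the $\phi_j^{\pm1}$ converge uniformly to the identity. The $\phi_j$ remain distinct in any closed surface that contains $Y$ essentially.
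\end{lemma}

{\bf Proof.} Put the base point on $\partial Y$. The Dehn twists about two intersecting separating curves generate a free group, in $Y$ and in any such closed surface. They act trivially on $H_1(Y)$. So they act on $(PSL_2\cx)^4$ fixing the trivial representation with derivative the identity. After rescaling, they and their inverses are as close as we like to the identity on the unit ball.

Let $Q_0$ consist of these four maps, and let $Q_{j+1}$ consist of the commutators of elements of $Q_j$. Ghys's lemma \cite{Gh,LR} says that, for holomorphic maps sufficiently close to the identity, the sets $Q_j$ converge uniformly to the identity on the ball of radius $1/2$. If $u$ and $v$ do not commute in a free group then neither do $[u,v]$ and $[u,v^{-1}]$. So each $Q_j$ contains a non-trivial element of the $j$th derived subgroup. Infinitely many of these elements are distinct. \qed

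\begin{prop}\label{recurrent}
There is a finite cover $S'$ of $S$ such that every representation of $\pi$ that is not discrete and faithful has recurrent restriction to $\pi_1(S')$.
\end{prop}

{\bf Proof.} Fix a hyperbolic structure on $S$, and let $a$ and $b$ be non-commuting. The axes of $a$ and $bab^{-1}$ project to each other in segments of length at most $\ell(a)$ plus a constant. Otherwise $a^{\pm1}bab^{-1}$ would move a point less than the systole. So there is a fixed $q$ such that $a^q$ and $ba^qb^{-1}$ pair the sides of four disjoint half-planes. The corresponding cover of $S$, marked by these two generators, has one of finitely many topological types. Each type has a finite cover containing an essential copy of $Y$.

Thus there is a finite list of quadruples of words in two letters with the following property. For every non-commuting $(a,b)$, one quadruple gives the standard generators of a copy of $Y$ in a cover of $S$. Choose $U$ so that every quadruple on the list maps $U\times U$ into $V$. Let $k$ be given by Theorem \ref{main}.

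By Scott's theorem \cite{Sc}, each such copy of $Y$ embeds in a finite cover $S''$ of $S$. Take one $S''$ for each non-commuting pair of words of length at most $k$. Let $S'$ be a characteristic finite cover of $S$ that covers all of them.

Suppose that $\rho$ is not discrete and faithful. If a simple curve $\gamma$ is elliptic, choose increasing integers $j$ such that $\rho(\gamma)^j$ tends to the identity and the $j$th power of the Dehn twist lifts to $S'$. These powers show recurrence.

Otherwise, after conjugating $\rho$ and composing it with an automorphism, its restriction to one of the chosen $Y\subset S''$ lies in $V$. Extend the $\phi_j$ by the identity to $S''$. The automorphisms preserving $\pi_1(S')$ have finite index, so after passing to a subsequence all the $\phi_i^{-1}\phi_j$ lift to $S'$. They give infinitely many mapping classes for each $i$, and $\rho\circ\phi_i^{-1}\phi_j\to\rho$ as $i,j\to\infty$. \qed

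{\bf Proof of Theorem \ref{virtual}.} It is classical that (1) implies (2) and (3).

A finite filling set of simple curves has finite stabilizer in $\Mod(S')$. So a recurrent representation has infinitely many simple curves of bounded length. By Proposition \ref{recurrent}, (2) implies that $\rho$ is discrete and faithful. An accidental parabolic would lift to a parabolic simple curve on $S'$. A degenerate end would give infinitely many simple curves of bounded length on $S$, and hence on $S'$. So $\rho$ is quasifuchsian.

A recurrent representation lies in no domain of discontinuity. So the set of $\rho$ satisfying (3) is an open set contained in $AH(S)$. By Sullivan's theorem \cite{Su}, the interior of $AH(S)$ is quasifuchsian space. \qed

\section{Further questions}

The main problem left open is to remove the cover from Theorem \ref{virtual}. By that theorem it is enough to show that condition (2), if it holds for the simple curves on $S$, also holds for those on $S'$. The following might be a step in this direction.

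\begin{conj}
The pairs in Theorem \ref{finite} can be chosen to have a number of crossings that is bounded independently of the genus.
\end{conj}

Our proof uses the hypothesis only on the two surfaces that bound the growing manifold. This suggests a version for other deformation spaces.

\begin{conj}
Let $N$ be a compact hyperbolizable 3-manifold with incompressible boundary. Then $AH(N)$ is defined by a semi-algebraic condition together with finitely many orbits of trace conditions under the mapping class group of $\partial N$.
\end{conj}

\end{document}
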